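\documentclass{elsarticle}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cylindrical singularities of stable solutions to a supercritical elliptic problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable solutions of $-\Delta u=\lambda\e^u$ in dimension $N\geq 11$. We prove that the singular set has locally finite $(N-10)$-dimensional measure and that, after removing a set of dimension at most $N-11$, it is locally contained in a $C^1$ manifold of dimension $N-10$. The blow-up is unique at every one of the remaining points. In exterior domains we prove that a cylindrical profile at infinity is unique and is approached at a power rate.
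\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega$ be an open subset of $\R^N$. We study solutions of
\begin{equation}\label{eq}
-\Delta u=\lambda\e^u\quad\text{in }\Omega
\end{equation}
near their singular points and, if $\Omega$ is an exterior domain, near infinity. Adding $\log\lambda$ to $u$ reduces the equation to $\lambda=1$, which we assume unless $\lambda$ is displayed. A \emph{stable solution} is a weak solution $u\in H^1_{loc}(\Omega)$, with $\e^u\in L^1_{loc}(\Omega)$, such that
\begin{equation}\label{stab}
\int\e^u\phi^2\leq\int|\nabla\phi|^2\quad\text{for all }\phi\in C_c^\infty(\Omega).
\end{equation}
The extremal solution of the Dirichlet problem in a bounded domain is the main example \cite{BVa}.

Bidaut-V\'eron and V\'eron \cite{BV} described, in dimension 3, the behavior at an isolated singularity and at infinity of solutions for which $|z|^2\e^u$ is bounded. D\'avila and L\'opez \cite{DL} constructed solutions outside an arbitrary obstacle, for all $N\geq3$ and small $\lambda$, that behave like $-2\log|z|+\log(2(N-2)/\lambda)$. Nonradial profiles for $4\le N\le 10$ were found by Miyamoto \cite{Mi}. In these works the profile is smooth on the unit sphere, which is the setting of Simon's convergence theorem \cite{S83}.

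The equation also has profiles that are singular on the sphere. If $V\subset\R^N$ is a linear subspace of codimension $n\geq3$, then
\[
W_V=\log\frac{2(n-2)}{\rho^2},\qquad \rho=\dist(\cdot,V),
\]
is a solution, and by Hardy's inequality it is stable exactly when $n\geq10$. We call $W_V$ a \emph{cylinder}. The cylinders explain the dimensional thresholds of the theory. There are no entire stable solutions for $N\leq 9$ \cite{F}, and the smooth ones in $\R^{10}$ are radial \cite{LWWW}. K.~Wang \cite{W} proved that the singular set $\Sigma$ of a stable solution, that is, the set of points near which it is not smooth, has Hausdorff dimension at most $N-10$. For general nonlinearities, see \cite{CFRS} for regularity when $N\le 9$, and \cite{FF} for $\eps$-regularity and dimension bounds.

A dimension bound leaves open what the singular set looks like, and whether the solution has a definite profile at a singular point. Our aim is to answer both questions on the top-dimensional part of $\Sigma$. A \emph{tangent cone} at $z\in\Sigma$ is an $L^1_{loc}$ limit of
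\[
u_{z,r}=u(z+r\,\cdot)+2\log r
\]
along a sequence $r\to0$. Let $\Sigma_n$ be the set of points of $\Sigma$ at which \emph{some} tangent cone is a cylinder of codimension $n$. For $0<r\le1$ put
\[
\omega_{10}(r)=\exp\big(-c\sqrt{|\log r|}\big),\qquad \omega_n(r)=r^c\quad(n\geq11),
\]
where $c>0$ is a small constant depending only on $N$.

\begin{theorem}\label{T1}
Assume $N\geq11$ and let $u$ be a stable solution in $\Omega$.
\begin{enumerate}[i)]
\item The set $\Sigma\setminus\Sigma_{10}$ has Hausdorff dimension at most $N-11$. It is countable if $N=11$.
\item Let $10\leq n<N$ and $z_0\in\Sigma_n$. There is $r_0>0$ such that for each $z\in\Sigma_n\cap B_{r_0}(z_0)$ there is a subspace $V(z)$ of codimension $n$ with
\begin{equation}\label{rate}
\|u_{z,r}-W_{V(z)}\|_{L^2(B_1)}\leq C(N)\,\omega_n(r/r_0)\quad\text{for }0<r<r_0.
\end{equation}
In particular, the tangent cone is unique at every point of $\Sigma_n$.
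\item Near each of its points, $\Sigma_n$ is contained in a $C^1$ submanifold of dimension $N-n$ with tangent spaces $V(z)$. The submanifold is of class $C^{1,c}$ if $n\geq11$.
\item $\mathcal H^{N-10}(\Sigma\cap\K)<\infty$ for every compact $\K\subset\Omega$.
\end{enumerate}
\end{theorem}

In dimension 11, for instance, the singular set has locally finite length and lies in the union of a countable set and countably many $C^1$ arcs. The second result concerns the exterior problem. Here the rate is a power in every codimension.

\begin{theorem}\label{T2}
Let $\D\subset\R^N$ be bounded and let $u$ be a classical solution of \eqref{eq} in $\R^N\setminus\overline\D$ such that $u+\log\lambda$ is stable outside some ball. Suppose that $u(R\,\cdot)+\log(\lambda R^2)\to W_V$ in $L^1_{loc}(\R^N\setminus\{0\})$ along one sequence $R\to\infty$, where $V$ has codimension $n$ and $10\leq n<N$. Then there are $C,\beta>0$ such that
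\[
R^{-N}\int_{R<|z|<2R}|u+\log\lambda-W_V|^2\leq CR^{-\beta}\quad\text{for all large }R.
\]
\end{theorem}

No symmetry and no bound on $|z|^2\e^u$ is assumed in either theorem. We do not classify the other tangent cones, and we do not claim that $\omega_{10}$ is optimal.

The main case is $n=10$, and it is degenerate. The linearized equation at $W_V$ has solutions of degree zero, of size $\rho^{-4}$ near $V$, that do not come from rotations. Thus neither the integrability condition of Allard and Almgren \cite{AA} nor its cylindrical versions \cite{S93,S94} are available. We use the convexity of the exponential instead. It makes $u-W_V$ a supersolution of the linearized equation, so that the projection on one degenerate mode is almost monotone. Adding the signed square of this projection to the usual energy gives a Lyapunov function that satisfies an inequality of \L{}ojasiewicz type.

The closest earlier work known to us is that of Sz\'ekelyhidi \cite{Sz}, who proved uniqueness of the tangent cone $C(S^3\times S^3)\times\R$ for area-minimizing hypersurfaces. That cone has a similar degeneracy, which he overcame with a substitute for the \L{}ojasiewicz inequality. Our argument is different and allows an axis of any dimension. Parts ii) and iii) of Theorem~\ref{T1} are modelled on the description of singular points in the obstacle problem \cite{C,Mo}. Part i) is the standard stratification. Part iv) combines iii) with the covering argument of Cheeger and Naber \cite{CN}; Naber and Valtorta \cite{NV} obtain bounds of this kind for harmonic maps by another route.

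\section{Preliminaries}

\subsection{Compactness}
The following estimates are special cases of those in \cite{F,W}. By density, \eqref{stab} holds for all compactly supported $\phi\in H^1$.

\begin{claim}\label{comp}
If $u$ is a stable solution in $B_{2r}$, then
\begin{equation}\label{morrey}
\int_{B_r}\e^u\leq Cr^{N-2},\qquad\int_{B_r}\e^{2u}\leq Cr^{N-4}.
\end{equation}
Consequently $u\in W^{2,2}_{loc}$. A sequence of stable solutions $u_i$ that is bounded in $L^1_{loc}$ has a subsequence converging in $H^1_{loc}$ to a stable solution $u$, with $\e^{u_i}\to\e^u$ in $L^1_{loc}$.
\end{claim}

\begin{proof}
The first bound is \eqref{stab} for a cut-off function $\eta$. Let $u_s=\min\{u,s\}$ and $F=\e^{u_s}(1+(u-s)_+)\leq\e^u$. Testing the equation with $\eta^2\e^{u_s}$ and \eqref{stab} with $\eta\e^{u_s/2}$, we get
\begin{align*}
\int\eta^2\e^{u+u_s}&=\int\eta^2\e^{u_s}|\nabla u_s|^2-\int F\Delta\eta^2,\\
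\int\eta^2\e^{u+u_s}&\leq\frac12\int\eta^2\e^{u_s}|\nabla u_s|^2+2\int\e^u|\nabla\eta|^2.
\end{align*}
Eliminating the gradient term and letting $s\to\infty$ gives the second bound. The rest follows from interior $W^{2,2}$ estimates.
\end{proof}

We shall use the $\eps$-regularity theorem of \cite{W}: there is $\eps_*(N)>0$ such that a stable solution in $B_1$ with $\int_{B_1}\e^u\leq\eps_*$ is smooth near the origin.

\subsection{Emden--Fowler variables}
Let $S=S^{N-1}$ and $\kappa=N-2$. Given a center $z$, the function $v(t,\theta)=u(z+\e^t\theta)+2t$ satisfies
\begin{equation}\label{EF}
v_{tt}+\kappa v_t+\Delta_Sv+\e^v=2\kappa.
\end{equation}
We call $v$ stable if $u$ is. By Claim~\ref{comp} we may multiply \eqref{EF} by $v_t$. This shows that
\[
\E(t)=\int_S\Big(\frac12|\nabla_\theta v|^2-\frac12v_t^2-\e^v+2\kappa v\Big)
\]
is locally absolutely continuous, with
\begin{equation}\label{mono}
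\E'(t)=\kappa\int_Sv_t^2.
\end{equation}
We write $\E_z$ when the center matters, and $\Theta(z)=\lim_{t\to-\infty}\E_z(t)$. This limit is $-\infty$ at regular points. Averages of $\E_z$ over intervals are continuous in $(z,u)$ for the convergence of Claim~\ref{comp}, so $\Theta$ is upper semicontinuous in $(z,u)$.

\subsection{Tangent cones}\label{cones}
Let $\K\subset\Omega$ be compact. Near $\K$, write $u$ as a harmonic function plus the Newtonian potential of $\e^u$. Then \eqref{morrey} gives $\int_{B_r(z)}|\nabla u|\leq Cr^{N-1}$ for $z\in\K$ and small $r$. Hence $u_{z,r}$ minus its mean over $B_1$ is bounded in $W^{1,1}_{loc}(\R^N)$. The mean is bounded above by Jensen's inequality. For $z\in\Sigma\cap\K$ it is also bounded below. Otherwise $\e^{u_{z,r}}$ would tend to zero in measure along a sequence, hence in $L^1(B_1)$ by \eqref{morrey}, against $\eps$-regularity.

Claim~\ref{comp} therefore applies to $u_{z,r}$, uniformly for $z\in\Sigma\cap\K$. In particular $\Theta$ is finite on $\Sigma$ and tangent cones exist. By \eqref{mono}, each tangent cone $U$ is a \emph{stable cone}: a stable solution in $\R^N$ with $U(r\,\cdot)+2\log r=U$ for all $r>0$.

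\begin{claim}\label{ten}
A stable cone that is invariant under translations along a subspace $V$ of codimension $l\leq10$ satisfies $l=10$ and equals $W_V$.
\end{claim}

\begin{proof}
Write $U=w(x/|x|)-2\log|x|$ with $x\in\R^l$. Local integrability of $\e^U$ forces $l\geq3$. The equation for $w$ shows that $\e^w$ has mean $2(l-2)$ on $S^{l-1}$. Testing \eqref{stab} with products, and using the optimality of Hardy's constant, we find
\[
\int_{S^{l-1}}\e^w\psi^2\leq\int_{S^{l-1}}|\nabla\psi|^2+\frac{(l-2)^2}4\psi^2\quad\text{for all }\psi.
\]
The choice $\psi=1$ gives $l\geq10$, with equality in the last display when $l=10$. The first variation at $\psi=1$ then gives $\e^w=16$.
\end{proof}

For a stable cone $U$ and any $\zeta$, the averages of $\E_\zeta$ tend to $\Theta_U(0)$ as $t\to\infty$. So $\Theta_U(\zeta)\leq\Theta_U(0)$. If equality holds, $U$ is also homogeneous about $\zeta$, by \eqref{mono}, and is therefore invariant along $\R\zeta$. Together with compactness and upper semicontinuity, these are the hypotheses of Almgren's stratification theorem (see \cite{Wh}, applied to $\e^\Theta$). It states that the points of $\Sigma$ at which no tangent cone is invariant along an $(l+1)$-dimensional subspace form a set of dimension at most $l$, which is countable if $l=0$. Taking $l=N-11$ and using Claim~\ref{ten} proves Theorem~\ref{T1}~i).

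\section{The Method}

Fix $10\le n<N$ and put $k=N-n$. From now on $V$ ranges over the compact manifold of $k$-dimensional subspaces, with a rotation invariant Riemannian distance $d$. Given $V$, we use coordinates $(x,y)\in V^\perp\times V$, so that $\rho=|x|$. Let $w_V$ be the restriction of $W_V$ to $S$ and let $\E_*$ be its energy, which does not depend on $V$. The map $V\mapsto w_V$ is an injective $C^1$ immersion into $L^2(S)$, whose tangent space is spanned by the functions $x_ay_b/\rho^2$. Hence $d(V,V')$ is comparable to $\|w_V-w_{V'}\|_{L^2(S)}$.

Let $v$ be a stable solution of \eqref{EF}. For an integer $j$ choose $V_j$ minimizing $\|v-w_V\|_{L^2([j-1,j]\times S)}$, and set
\[
I_j=[j-3,j+3],\qquad\eps_j=\|v-w_{V_j}\|_{L^2(I_j\times S)},\qquad D_j=\iint_{I_j\times S}v_t^2 .
\]
Minimality and the triangle inequality give, for every $V$,
\begin{equation}\label{elem}
\eps_j\leq C\|v-w_V\|_{L^2(I_j\times S)},\quad d(V_j,V_{j+1})\leq C\eps_j,\quad\eps_j\leq C(\eps_{j+1}+D_j^{1/2}).
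\end{equation}
Both theorems will be deduced from the next result.

\begin{proposition}\label{P1}
There are $\delta_0,C>0$, depending only on $N$, with the following property. Let $a<b$ be integers and let $v$ be a stable solution in a neighborhood of $[a-3,b+3]\times S$ such that
\[
\eps_b\leq\delta_0,\qquad\int_{a-3}^{b+3}\!\!\int_Sv_t^2\leq\delta_0^2 .
\]
Then $\eps_j\leq C\,\omega_n\big(\e^{-\min\{j-a,\,b-j\}}\big)$ for $a\leq j\leq b$.
\end{proposition}

The difference $\varphi=u-W_V$ solves
\begin{equation}\label{lin}
-L\varphi=\mathcal R,\qquad L=\Delta+\e^{W_V},\qquad\mathcal R=\e^{W_V}g(\varphi),
\end{equation}
where $g(s)=\e^s-1-s\geq0$. In integrals over $\R\times S$, the functions $\rho$, $W_V$ and $\mathcal R$ are understood with $\rho$ evaluated at $\theta$. After a translation in $t$, the two conventions differ by bounded factors on $I_j\times S$.

When $n=10$, the function
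\[
\Psi_V=\rho^{-4}\Big(|y|^4-(k+2)\rho^2|y|^2+\frac{k(k+2)}8\rho^4\Big)
\]
is homogeneous of degree zero and solves $L\Psi_V=0$ outside $V$. It changes sign, but it is positive and large near $V$, where $\mathcal R$ concentrates. To exploit this, fix a smooth nondecreasing $\sigma$ with $\sigma=0$ for $t\leq-1$ and $\sigma=1$ for $t\geq0$. Put
\[
\chi(t)=\sigma(t)-\sigma(t-1),\qquad\xi=\kappa\sigma'-\sigma''.
\]
Then $\chi\geq0$, $\chi(0)=\int\chi=1$ and $\int\xi=\kappa$. Define
\[
M_j(V)=-\iint\xi(t-j)(v-w_V)\Psi_V,\qquad M_j=M_j(V_j),
\]
and, with $\rho$ and $\mathcal R$ taken relative to $V_j$,
\[
\mu_j=\iint\chi(t-j)\rho^{-4}\mathcal R .
\]
For $n\geq11$ we set $M_j=0$. Either the energy controls the distance to the cylinders, or these two quantities do.

\begin{proposition}\label{P2}
There are $\bar\eps,K,c_0>0$, depending only on $N$, such that if $v$ is stable near $I_j\times S$ and $\eps_j\leq\bar\eps$, then one of the following holds:
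\begin{enumerate}[a)]
\item $\eps_j^2\leq KD_j$;
\item $n=10$, $M_j\geq c_0\eps_j$ and $\mu_j\geq c_0\eps_j/|\log\eps_j|$.
\end{enumerate}
\end{proposition}

Section~4 contains the linear theory. Propositions~\ref{P2} and \ref{P1} are proved in Sections~5 and 6, and the theorems in Sections~7 and 8.

\section{The Operator $\Delta+\e^{W_V}$}

Put
\[
m=\frac{n-2}2,\qquad\nu_0=\sqrt{m^2-4m},\qquad\gamma=m-\nu_0 .
\]
Then $\gamma=4$ for $n=10$, $\gamma=3$ for $n=11$, and $2<\gamma<3$ for $n\geq12$. A computation gives
\begin{equation}\label{conj}
L(\rho^{-m}h)=\rho^{-m}\Big(h_{\rho\rho}+\frac{h_\rho}\rho+\Delta_yh+\frac{\Delta_{S^{n-1}}h-\nu_0^2h}{\rho^2}\Big).
\end{equation}

\subsection{A Caccioppoli Inequality}
Define the energy density
\[
e(\phi)=\rho^{-2m}|\nabla(\rho^m\phi)|^2+\nu_0^2\rho^{-2}\phi^2 .
\]
For compactly supported $\phi\in H^1$ we have
\[
Q(\phi):=\int|\nabla\phi|^2-\e^{W_V}\phi^2=\int e(\phi).
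\]
Indeed, this follows from \eqref{conj} if $\phi$ vanishes near $V$, and then in general by density and Hardy's inequality. If $\phi$ is supported in $\{\rho\leq R\}$, the elementary inequality $\int_0^Rh^2\,d\rho\leq4R\int_0^Rh_\rho^2\,\rho\,d\rho$, valid when $h(R)=0$, gives
\begin{equation}\label{hardy}
\int\phi^2/\rho\leq4R\,Q(\phi).
\end{equation}

\begin{lemma}\label{cacc}
Let $A'\Subset A$ be bounded annuli centered at the origin and let $u$ be a stable solution in $A$. For every $V$, the function $\varphi=u-W_V$ satisfies
\[
\int_{A'}e(\varphi)+\frac{\varphi^2}\rho+(z\cdot\nabla\varphi)^2+|\varphi|\mathcal R\leq C\int_A\varphi^2 .
\]
\end{lemma}

\begin{proof}
We localize the convexity argument by which stable solutions are usually compared, as in \cite{BVa}. Let $\eta\in C_c^\infty(A)$ equal 1 on $A'$, and write $\varphi=\varphi_+-\varphi_-$. Testing \eqref{lin} with $\eta^2\varphi_\pm$ gives
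\begin{equation}\label{pm}
Q(\eta\varphi_\pm)=\int|\nabla\eta|^2\varphi_\pm^2\pm\int\eta^2\varphi_\pm\mathcal R .
\end{equation}
Combine the identity for $\varphi_+$ with \eqref{stab} for $\phi=\eta\varphi_+$. The result is
\[
\int\eta^2\varphi_+\e^{W_V}(\varphi\e^\varphi-\e^\varphi+1)\leq\int|\nabla\eta|^2\varphi_+^2 .
\]
Since $s\e^s-\e^s+1\geq g(s)$ for $s\geq0$, the left side is at least $\int\eta^2\varphi_+\mathcal R$. Returning to \eqref{pm} we obtain
\[
Q(\eta\varphi)+\int\eta^2|\varphi|\mathcal R\leq3\int|\nabla\eta|^2\varphi^2 .
\]
We conclude by \eqref{hardy} and the identity $z\cdot\nabla\varphi=\rho^{-m}z\cdot\nabla(\rho^m\varphi)-m\varphi$.
\end{proof}

As $g(s)\leq s^2+|s|g(s)$ for all $s$, the lemma also gives, for each $\rho_0>0$,
\begin{equation}\label{away}
\int_{A'\cap\{\rho\geq\rho_0\}}\mathcal R\leq C(\rho_0)\int_A\varphi^2 .
\end{equation}

\subsection{Homogeneous Solutions}
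Let $\nu\geq0$ and let $q(y)$ be a homogeneous polynomial of degree $i$. By recursion on the powers of $\rho$, there is a unique polynomial $P_q(\rho,y)$, even in $\rho$ and homogeneous of degree $i$, such that $P_q(0,y)=q(y)$ and $h=\rho^\nu P_q$ solves
\begin{equation}\label{mode}
h_{\rho\rho}+\frac{h_\rho}\rho+\Delta_yh=\frac{\nu^2}{\rho^2}h .
\end{equation}

\begin{lemma}\label{kernel}
Let $J$ be homogeneous of degree zero, with $LJ=0$ outside $V$ and $J^2+e(J)$ integrable on an annulus. Then $J$ is the sum of a linear combination of the functions $x_ay_b/\rho^2$ and a term $-\rho^{-\gamma}P_q$. Here $\nu=\nu_0$, the polynomial $q$ has degree $\gamma$, and $q=0$ if $n\geq12$.
\end{lemma}

\begin{proof}
Expand $\rho^mJ$ in spherical harmonics of $x/|x|$. A coefficient $h(\rho,y)$ of a harmonic of degree $\ell$ is homogeneous of degree $m$ and solves \eqref{mode} with $\nu^2=\nu_0^2+\ell(\ell+2m)$. Regard $h$ as a function on $\R^2\times\R^k$ that is radial in the first factor. On the unit sphere $S^{k+1}$ it has finite energy and is an eigenfunction of $-\Delta+\nu^2/\rho^2$ with eigenvalue $m(m+k)$. The set $\{\rho=0\}$ plays no role here: it has codimension two, so functions vanishing near it are dense in the energy space.

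The functions $\rho^\nu P_q$ are eigenfunctions of finite energy, with eigenvalues $(i+\nu)(i+\nu+k)$. On the sphere $\rho^2=1-|y|^2$. Counting dimensions, we see that the $P_q$ of degree at most $i$ span all polynomials in $y$ of degree at most $i$. These eigenfunctions are therefore complete among functions radial in the first factor. So $h=0$ unless $i=m-\nu$ is a nonnegative integer, in which case $h=\rho^\nu P_q$ with $q$ of degree $i$.

For $\ell=0$ we have $m-\nu=\gamma$. For $\ell=1$ we have $\nu=m-1$ and $i=1$, which gives the functions $x_ay_b/\rho^2$. For $\ell\geq2$ we have $\nu>m$.
\end{proof}

\subsection{Averages}
Let $n\in\{10,11\}$. Then $p=2+2\nu_0$ equals $2$ or $5$. A function of $(\rho,y)$ will be identified with a function on $\R^p\times\R^k$ that is radial in the first factor. A bar denotes the mean over the spheres $|x|=\rho$.

\begin{lemma}\label{subh}
Let $u$ be a stable solution in an annulus. Then $\rho^{-\gamma}\mathcal R$ is locally integrable there, and $h=-\rho^\gamma\bar\varphi$ satisfies
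\[
\Delta h=\rho^\gamma\overline{\mathcal R}\geq0
\]
in the sense of distributions in the corresponding annulus of $\R^p\times\R^k$, including the set $\{\rho=0\}$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a test function in $\R^p\times\R^k$, radial in the first factor, and let $\Phi=\rho^{-\gamma}\zeta$. By \eqref{conj}, $L\Phi=\rho^{-\gamma}\Delta\zeta$. Since $\rho^{n-1-2\gamma}=\rho^{p-1}$, what we must prove is
\begin{equation}\label{noflux}
\int\varphi\,L\Phi=-\int\mathcal R\,\Phi .
\end{equation}
Test \eqref{lin} with $\Phi\,\eta(\rho/s)$, where $\eta$ is nondecreasing, zero on $[0,1]$ and one on $[2,\infty)$. The terms that contain derivatives of $\eta$ are bounded by
\[
C\|\varphi/\rho\|_{L^2(T_s)}\|\rho^{-\gamma-1}\|_{L^2(T_s)},\qquad T_s=\{s<\rho<2s\}\cap\operatorname{supp}\zeta .
\]
The second factor is $O(s^{\nu_0})$. The first tends to zero as $s\to0$, because $\varphi\in H^1_{loc}$ and hence $\varphi/\rho\in L^2_{loc}$. Monotone convergence gives the integrability and \eqref{noflux} for $\zeta\geq0$, and the general case follows.
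\end{proof}

\section{Proof of Proposition~\ref{P2}}

We argue by contradiction. After translations in $t$ and rotations, we have a sequence of stable solutions for which $j=0$ and $V_0=V$. Omitting the index of the sequence and writing $\eps,D,M,\mu$ for $\eps_0,D_0,M_0,\mu_0$, we have $\eps>0$, $\eps\to0$ and $D/\eps^2\to0$. If $n=10$, we may assume in addition that
\begin{equation}\label{alt}
\limsup M/\eps\leq0\qquad\text{or}\qquad\mu|\log\eps|/\eps\to0 .
\end{equation}

\emph{The limit.} By Lemma~\ref{cacc}, on $[-2,2]\times S$ the functions $\varphi/\eps$ are bounded in $H^1$ away from $V$, and $\iint\varphi^2/(\eps^2\rho)$ is bounded. A subsequence therefore converges there in $L^2$ to a function $J$. As $\|\varphi_t\|_{L^2(I_0\times S)}=o(\eps)$, the limit is independent of $t$ and the convergence holds in $L^2(I_0\times S)$. In particular $J\neq0$.

By \eqref{away}, $LJ=0$ outside $V$, and by lower semicontinuity $e(J)$ is integrable on an annulus. The minimality of $V_0$ makes $J$ orthogonal to the functions $x_ay_b/\rho^2$. Lemma~\ref{kernel} now shows that $n\in\{10,11\}$ and
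\[
J=-\rho^{-\gamma}P_q,\qquad q\not\equiv0 .
\]
The subharmonic functions $h/\eps$ of Lemma~\ref{subh} converge to $P_q$ in $L^2$ on an annulus around the unit sphere of $\R^p\times\R^k$.

\emph{The sign of $q$.} Suppose that $q(y_0)<0$ with $|y_0|=1$. By the mean value inequality there is $c_1>0$ such that, far along the sequence, $h\leq-c_1\eps$ a.e.\ in a fixed neighborhood of $(0,y_0)$. Jensen's inequality gives
\[
\overline{\e^u}\geq\e^{W_V}\exp(c_1\eps\rho^{-\gamma})
\]
there, contradicting $\e^u\in L^1_{loc}$. Hence $q\geq0$. For $n=11$ this is impossible, since $q$ is a nonzero cubic form. So $n=10$.

The average of $q$ over $O(k)$ is $\bar q|y|^4$ with $\bar q>0$. The average of $\rho^{-4}P_q$ is then $\bar q\,\Psi_V$. As $\Psi_V\in L^2(S)$, we find
\[
M/\eps\to\kappa\bar q\int_S\Psi_V^2>0 .
\]
Thus the second alternative in \eqref{alt} holds.

\emph{The size of $\mu$.} Take $\zeta(y)\geq0$ smooth, of integral one, and supported in a small neighborhood of a unit vector at which $q>0$. For small $\rho$ put
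\[
H(\rho)=\int h\,\zeta\,dy,\qquad f_1(\rho)=\int\rho^4\overline{\mathcal R}\,\zeta\,dy,\qquad f_2(\rho)=\int h\,\Delta\zeta\,dy .
\]
By Lemma~\ref{subh}, $\Delta H=f_1-f_2$ in a fixed disc of $\R^2$. On this disc $\|f_1\|_{L^1}\leq C\mu$, because $\chi(0)=1$, and $\|f_2\|_{L^2}\leq C\eps$. Therefore
\begin{equation}\label{slope}
\rho H'(\rho)=\int_0^\rho(f_1-f_2)\,s\,ds\leq C\mu+C\eps\rho .
\end{equation}
Let $4c_2=\int q\zeta>0$. Choose $\rho_1>0$ so small that $\int P_q\zeta\,dy\geq3c_2$ for $\rho\leq\rho_1$, and $C\rho_1\leq c_2/2$ for the constant in \eqref{slope}. By the $L^2$ convergence, $H\geq2c_2\eps$ at some point of $(\rho_1/2,\rho_1)$. Integrating \eqref{slope} inwards from that point, and using $\mu|\log\eps|=o(\eps)$, we get
\[
H(\rho)\geq c_2\eps\qquad\text{for }\eps^{1/4}\leq\rho\leq2\eps^{1/4}.
\]
The function $g$ is convex, and decreasing on $(-\infty,0)$. So on the same interval
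\[
f_1(\rho)\geq16\rho^2g\big(-H(\rho)/\rho^4\big)\geq16\rho^2g(-c_2/16).
\]
Integrating against $\rho\,d\rho$ shows that $\mu/\eps$ is bounded below by a positive constant. This contradicts \eqref{alt}.\qed

\section{Proof of Proposition~\ref{P1}}

In this section $c$ and $C$ are positive constants depending only on $N$. We begin with two estimates.

\begin{lemma}\label{incr}
We have
\begin{equation}\label{Ebound}
|\E(j)-\E_*|\leq C\eps_j^2,\qquad|M_j|\leq C\eps_j,
\end{equation}
and, if $n=10$,
\begin{equation}\label{Mincr}
M_{j+1}-M_j\geq c\mu_j-C\eps_j^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $V=V_j$ and $\varphi=v-w_V$. The bound on $M_j$ follows from $\Psi_V\in L^2(S)$. The equation for $w_V$ gives
\[
\E(t)-\E_*=\int_S\Big(\frac12|\nabla_\theta\varphi|^2-\frac12\varphi_t^2-\mathcal R\Big).
\]
Let $\tilde\chi=\chi(\cdot-j\pm1)$. Testing the equation for $\varphi$ with $\tilde\chi\varphi$ eliminates $|\nabla_\theta\varphi|^2$ and leaves
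\begin{align*}
\int\tilde\chi\,(\E-\E_*)={}&\iint\tilde\chi\Big[\e^{w_V}\Big(\frac{\varphi(\e^\varphi-1)}2-g(\varphi)\Big)-\varphi_t^2\Big]\\
&+\frac14\iint(\tilde\chi''-\kappa\tilde\chi')\varphi^2 .
\end{align*}
Since $|s(\e^s-1)/2-g(s)|\leq C|s|g(s)$, the right side is $O(\eps_j^2)$ by Lemma~\ref{cacc}. As $\E$ is monotone, $\E(j)$ lies between these two averages of $\E$. This proves \eqref{Ebound}.

Now let $n=10$. We apply \eqref{noflux} to $\Phi=|z|^{-\kappa}\chi(\log|z|-j)\Psi_V$. Since $\chi''-\kappa\chi'=\xi(\cdot-1)-\xi$, we obtain
\[
M_{j+1}(V_j)-M_j=\iint\chi(t-j)\,\mathcal R\,\Psi_{V}.
\]
On $S$ we have $\Psi_V\geq c\rho^{-4}-C\mathbf 1_{\{\rho\geq c\}}$. By \eqref{away}, the right side is thus at least $c\mu_j-C\eps_j^2$.

It remains to replace $M_{j+1}(V_j)$ by $M_{j+1}$. By \eqref{elem} there is a skew matrix $X$, with $|X|\leq C\eps_j$, such that $V^\tau=\e^{\tau X}V_j$ joins $V_j$ to $V_{j+1}$ as $\tau$ runs over $[0,1]$. Write $w^\tau,\Psi^\tau,\rho_\tau$ for the objects attached to $V^\tau$. Then $\Psi^\tau$ is a $C^1$ curve in $L^s(S)$ for $s<2$, and $w^\tau$ is a $C^1$ curve in $L^s(S)$ for $s<10$. Also $v\in L^s_{loc}$ for some $s>2$. So we may differentiate $M_{j+1}(V^\tau)$ under the integral.

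The function $\partial_\tau w^\tau$ is odd in the variable normal to $V^\tau$, hence orthogonal to $\Psi^\tau$. Moreover $|\partial_\tau\Psi^\tau|\leq C\eps_j\rho_\tau^{-5}$. With integrals over $[j,j+1]\times S$, it follows that
\[
\Big|\frac{d}{d\tau}M_{j+1}(V^\tau)\Big|\leq C\eps_j\Big(\iint\frac{(v-w^\tau)^2}{\rho_\tau}\Big)^{1/2}\Big(\iint\rho_\tau^{-9}\Big)^{1/2}\leq C\eps_j^2 .
\]
The last step uses Lemma~\ref{cacc} for $V^\tau$, and the integrability of $\rho^{-9}$ in codimension 10. This proves \eqref{Mincr}.
\end{proof}

\emph{The Lyapunov function.} Define
\[
E_j=\sum_{i=j-3}^{j+2}(\E(i)-\E_*),\qquad G_j=E_j+M_j|M_j| .
\]
By \eqref{mono} and \eqref{Ebound},
\begin{equation}\label{Gb}
E_{j+1}-E_j=\kappa D_j,\qquad|G_j|\leq C\max_{|i-j|\leq3}\eps_i^2 .
\end{equation}
Let $\Lambda(s)=s/|\log s|$ if $n=10$ and $\Lambda(s)=s$ if $n\geq11$. We claim that, after decreasing $\bar\eps$,
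\begin{equation}\label{Gi}
G_{j+1}-G_j\geq c\Lambda(\eps_j^2)\qquad\text{whenever }\eps_j\leq\bar\eps .
\end{equation}
In case a) of Proposition~\ref{P2}, $E_j$ increases by at least $\kappa\eps_j^2/K$, while by Lemma~\ref{incr} the term $M_j|M_j|$ decreases by at most $C\eps_j^3$. In case b), $E_j$ does not decrease, $M_j\geq c_0\eps_j$, and \eqref{Mincr} gives $M_{j+1}-M_j\geq c\eps_j/|\log\eps_j|$. So \eqref{Gi} holds in both cases.

\emph{The solution stays near the cylinders.} We show by descending induction that $\eps_j\leq C_1\delta_0$ for $a\leq j\leq b$, with $C_1$ depending only on $N$. Suppose this holds for the indices above $j$. By \eqref{elem}, $\eps_j\leq C(C_1+1)\delta_0$, which is at most $\bar\eps$ if $\delta_0$ is small. Then $G_j\leq G_b$ by \eqref{Gi}, and so
\[
M_j|M_j|\leq M_b|M_b|+E_b-E_j\leq C\delta_0^2 .
\]
Also $D_j\leq\delta_0^2$. Either case of Proposition~\ref{P2} now yields $\eps_j\leq C\delta_0$, with $C$ independent of $C_1$. This closes the induction.

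\emph{Decay.} The sequence $G_j$ is nondecreasing on $[a,b]$, and $|G_j|\leq C\delta_0^2$ on $[a+3,b-3]$. For $a+3\leq j\leq b-4$, \eqref{Gb} and \eqref{Gi} give
\[
G_{j+4}-G_{j-3}\geq c\Lambda(|G_j|).
\]
Let $n=10$. As long as $G$ is positive, this inequality and monotonicity show that $(\log G)^2$ drops by a fixed amount each time the index increases by 7. As long as $G$ is negative, $(\log|G|)^2$ drops by a fixed amount each time the index decreases by 7. For $n\geq11$ the same is true of $|\log|G||$. Hence
\[
|G_j|\leq C\,\omega_n\big(\e^{-\min\{j-a,\,b-j\}}\big)\qquad\text{for }a+3\le j\le b-3 .
\]
Finally, $\eps_j^4\leq\Lambda(\eps_j^2)\leq C(|G_j|+|G_{j+1}|)$. After decreasing the constant in $\omega_n$, this is the required bound. For $j$ near $a$ or $b$ the bound follows from $\eps_j\le C_1\delta_0$.\qed

\section{Proof of Theorem~\ref{T1}}

Part i) was proved in Section~\ref{cones}.

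\subsection{Uniqueness and Regularity}
For a small $\delta=\delta(N)$, call the scale $r$ \emph{good} at $z_0$ if $B_{\e^8r}(z_0)\Subset\Omega$ and $u_{z_0,r}$ is $\delta$-close in $L^2(B_{\e^8})$ to a cylinder $W_V$ of codimension $n$. Every point of $\Sigma_n$ has arbitrarily small good scales, by Claim~\ref{comp}. We prove ii) and iii) in the following uniform form.

\begin{claim}\label{good}
There is $\tau=\tau(N)>0$ such that, if $r$ is good at $z_0$, then \eqref{rate} holds with $r_0=\tau r$. Moreover $\Sigma_n\cap B_{\tau r}(z_0)$ is contained in the graph of a function over $z_0+V$ that has the regularity stated in iii) and whose Lipschitz constant is bounded in terms of $N$.
\end{claim}

\begin{proof}
We may assume that $z_0=0$ and $r=1$. Let $z\in\Sigma_n\cap B_\tau$ and let $v$ be centered at $z$. Translations are continuous in $L^2$, so for small $\tau$ we have $\|v-w_V\|_{L^2([-3,6]\times S)}\leq C\delta$. By \eqref{elem}, $\eps_0+\eps_3\leq C\delta$. Since $z\in\Sigma_n$, we have $\Theta(z)=\E_*$, and \eqref{mono} and \eqref{Ebound} give
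\[
\kappa\int_{-\infty}^3\int_Sv_t^2=\E(3)-\E_*\leq C\delta^2 .
\]
Apply Proposition~\ref{P1} with $b=0$ and $a\to-\infty$. We get $\eps_j\leq C\omega_n(\e^j)$ for $j\leq0$. This sequence is summable, so by \eqref{elem} the subspaces $V_j$ converge to some $V(z)$. After decreasing the constant in $\omega_n$,
\[
\|v-w_{V(z)}\|_{L^2(I_j\times S)}\leq C\omega_n(\e^j).
\]
Summing over annuli gives \eqref{rate}. The bound $\eps_j\leq C_1\delta_0$ from Section~6 holds with $C\delta$ in place of $\delta_0$. Thus $d(V(z),V)\leq C\delta+C\sum_{j\le0}\min\{\delta,\omega_n(\e^j)\}$, which is small if $\delta$ is.

Let $z,z'\in\Sigma_n\cap B_\tau$ be distinct and put $s=|z-z'|$. We compare the estimates for $u_{z,s}$ and $u_{z',2s}$, and find
\[
\big\|W_{V(z)}-W_{V(z')}\big(\cdot-(z'-z)/s\big)\big\|_{L^2(B_1)}\leq C\omega_n(2s).
\]
The map that sends an affine $k$-plane $\Pi$ to $\log\dist(\cdot,\Pi)\in L^2(B_1)$ is an injective $C^1$ immersion. It is therefore bi-Lipschitz on the compact set of planes that meet $\overline B_1$. Hence
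\[
d(V(z),V(z'))+\frac{\dist(z'-z,V(z))}{|z'-z|}\leq C\omega_n(2|z'-z|).
\]
For small $\tau$, this shows that $\Sigma_n\cap B_\tau$ is a Lipschitz graph over a subset of $V$. It also gives the hypotheses of Whitney's extension theorem for the first order jets defined by $V(z)$, with modulus $\omega_n$, and these hypotheses pass to the closure. The claim follows.
\end{proof}

\subsection{Finite Measure}
Now let $n=10$, so that $k=N-10$. By i), it suffices to bound $\mathcal H^k(\Gamma)$ for $\Gamma=\Sigma_{10}\cap\K$. Fix $r_*>0$ small compared with $\dist(\K,\partial\Omega)$. Let $r_i=s^ir_*$, where $s\in(0,1)$ is chosen below. Given $\eta>0$, call $z\in\Gamma$ \emph{pinched at $i$} if $r_i\leq\eta^2r_*$ and
\[
\E_z(\log(r_i/\eta))-\E_z(\log(\eta r_i))\leq\eta .
\]
The total drop $\E_z(\log r_*)-\E_*$ is bounded on $\Gamma$. So each point fails to be pinched for at most $m_0$ indices, with $m_0$ independent of the point.

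Given $s$, we can choose $\eta$ with the following property. If $z$ is pinched at $i$ and $r_i$ is not good at $z$, then all points of $\Gamma\cap B_{r_i}(z)$ that are pinched at $i$ lie within $sr_i/4$ of an affine $(k-1)$-plane. Indeed, suppose this fails along a sequence $\eta\to0$. By Section~\ref{cones}, the functions $u_{z,r_i}$ subconverge to a stable cone $U$, which is homogeneous also about every limit of rescaled pinched points. These limits lie in the subspace along which $U$ is invariant. That subspace has dimension at most $k-1$, since otherwise $U$ would be a cylinder of codimension 10 by Claim~\ref{ten}, and $r_i$ would be good. This is a contradiction.

Let $\Gamma_l$ be the set of points of $\Gamma$ at which none of $r_0,\dots,r_l$ is good. Split it into at most $(l+2)^{m_0}$ classes, according to the set of indices $i\leq l$ at which a point is not pinched. Cover one class by balls of radius $r_i$ centered in the class, successively for $i=0,\dots,l$. Passing from $i$ to $i+1$ multiplies the number of balls by at most $C_0s^{1-k}$ if the class is pinched at $i$, and by at most $C_0s^{-N}$ otherwise. Here $C_0$ depends only on $N$. So $\Gamma_l$ is covered by $C(l+2)^{m_0}(C_0s^{1-k})^l$ balls of radius $r_l$, with $C$ independent of $l$.

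At the points of $\Gamma_l\setminus\Gamma_{l+1}$ the scale $r_{l+1}$ is good. By Claim~\ref{good}, the part of this set in each of the balls has measure at most $Cr_l^k$. Therefore
\[
\mathcal H^k(\Gamma_l\setminus\Gamma_{l+1})\leq C(l+2)^{m_0}(C_0s)^l,
\]
and likewise $\mathcal H^k(\Gamma\setminus\Gamma_0)<\infty$. By ii), all small scales are good at each point of $\Gamma$, so $\bigcap_l\Gamma_l=\emptyset$. Choosing $s$ with $C_0s<1$ and summing over $l$ proves iv).\qed

\section{The Case of Exterior Domains}

We prove Theorem~\ref{T2}. Replace $u$ by $u+\log\lambda$ and take the center at the origin. Then $v$ is stable for large $t$. By the hypothesis and Claim~\ref{comp}, there are integers $b_i\to\infty$ with $\eps_{b_i}\to0$. By \eqref{Ebound} and monotonicity, $\E(t)\to\E_*$ as $t\to\infty$. So $\int_{a-3}^\infty\int_Sv_t^2\leq\delta_0^2$ for some integer $a$.

Apply Proposition~\ref{P1} with $b=b_i$ and let $i\to\infty$. We get
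\begin{equation}\label{first}
\eps_j\leq C\omega_n(\e^{a-j})\qquad\text{for }j\geq a .
\end{equation}
For $n\geq11$ this decay is exponential in $j$. For $n=10$ we improve it by using the sign in Proposition~\ref{P2}~b).

Put $\mathcal S_j=\sum_{i\geq j}\eps_i^2$. Since $M_j\to0$, summing \eqref{Mincr} gives $M_j\leq C\mathcal S_j$. Both cases of Proposition~\ref{P2} therefore imply, for large $j$,
\[
\eps_j^2\leq KD_j+C\mathcal S_j^2 .
\]
By \eqref{mono} and \eqref{Ebound}, $\sum_{i\geq j}D_i\leq C(\E_*-\E(j-3))\leq C\eps_{j-3}^2$. Summing the previous inequality we find
\[
\mathcal S_j\leq C\eps_{j-3}^2+C\mathcal S_j\sum_{i\geq j}\mathcal S_i .
\]
The last sum tends to zero by \eqref{first}. Hence $\mathcal S_j\leq C\eps_{j-3}^2\leq C(\mathcal S_{j-3}-\mathcal S_j)$ for large $j$, and $\mathcal S_j$ decays exponentially.

In all cases, then, $\eps_j$ decays exponentially. By \eqref{elem}, the subspaces $V_j$ converge at an exponential rate, and their limit must be the given $V$. This is the assertion of the theorem.\qed

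\begin{remark}
Solutions as in Theorem~\ref{T2} exist outside every smooth obstacle when $\log\lambda<\min_{\partial\D}W_V$. Let $U$ be a regular radial solution in $\R^n$, and put $U_\alpha(x,y)=U(\alpha|x|)+2\log\alpha$. For $n\geq10$ these functions increase from $-\infty$ to $W_V$ as $\alpha$ runs over $(0,\infty)$; see the phase plane analysis in \cite[Section~2]{DL}. Choose $\alpha'<\alpha$ with $U_{\alpha'}\leq\log\lambda\leq U_\alpha$ on $\partial\D$. The method of sub and supersolutions gives a solution of \eqref{eq} that vanishes on $\partial\D$ and satisfies $U_{\alpha'}\leq u+\log\lambda\leq U_\alpha$. It is stable because $u+\log\lambda\le W_V$, and its profile at infinity is $W_V$.
\end{remark}

\end{document}
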